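\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{cond}{Condition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Hd}{\mathcal{H}_d}
\newcommand{\Cov}{\mathcal{C}_\ve}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\capa}{cap}
\newcommand{\proofof}[1]{\medskip\noindent{\bf Proof of #1:}}
\newcommand{\QED}{\hfill $\Box$\medskip}

\begin{document}

\title[Brownian cover times and Pickands constants]{Gumbel fluctuations of Brownian cover times and generalized Pickands constants}
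\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The time that Brownian motion needs to come within distance $\ve$ of every point of a closed Riemannian manifold of dimension $d\ge3$ has been known to leading order. We determine its limit law. After an explicit centering and scaling, the cover time converges with all its moments to the Gumbel distribution. The centering contains a double logarithm, which is absent for random walks on discrete tori. It also contains the generalized Pickands constant of a concave random field, which we evaluate through its Dieker--Yakir representation. We further obtain the exact asymptotics of the upper tail, and show that the last uncovered regions form a Poisson process of typical cells of a Poisson hyperplane mosaic. The same results hold for isotropic $\alpha$-stable motions with $\alpha<d$.
\end{abstract}

\maketitle

\section{Introduction}

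Let $X$ be Brownian motion on a closed, connected Riemannian manifold $M$ of dimension $d\ge 3$ and volume $V$. Its $\ve$-cover time $\Cov$ is the first time at which the path has come within distance $\ve$ of every point of $M$. The leading order of this time is classical: in probability,
\begin{equation}\label{first}
\Cov\sim \frac{V}{\kappa\,\ve^{d-2}}\; d\ln (1/\ve),\quad \ve\downarrow0,\qquad\text{where } \kappa=\frac{2\pi^{d/2}}{\Gamma(d/2-1)} .
\end{equation}
The asymptotics of the mean on spheres go back to \citet{Matthews}, and \eqref{first} on general manifolds is due to \citet{DPR}. On the flat torus, \citet{GdH} proved a large deviation principle on the scale of \eqref{first}, leaving finer asymptotics open. To our knowledge, neither the second-order term of $\Cov$ nor a limit law has been established for any manifold of dimension $d\ge3$.

Much more is known for two neighbouring problems. For simple random walk on the discrete torus of dimension $d\ge3$, \citet{Belius} proved that the cover time has Gumbel fluctuations; see \citet{BHT} for other transitive graphs. In dimension two, the leading order, the second-order term and tightness were obtained by \citet{DPRZ}, \citet{BK} and \citet{BRZ}, respectively. Very recently, limit laws were proved by \citet{DRZ} for Brownian motion on the two-dimensional torus, and by \citet{LS} and \citet{Zhou} for planar random walks.

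The lattice results do not carry over to $\Cov$. The last vertices visited by a random walk are isolated, so that counting them identifies the centering. The last uncovered points of $M$ form regions of random shape, with diameter much smaller than $\ve$. The centering depends on the number of these regions, whereas one-point probabilities only give their total volume.

In extreme value theory, the passage from volume to number is made by Pickands constants. For a random field $W$ with $W(0)=0$ and $\EE\{e^{W(z)}\}=1$, whose associated max-stable field is stationary, the generalized Pickands constant is
\begin{equation}\label{pick}
\mathcal H_W=\lim_{T\to\infty}T^{-d}\,\EE\Big\{\sup_{z\in[0,T]^d}e^{W(z)}\Big\}.
\end{equation}
For fractional Brownian motion with its natural drift, \citet{DY} found the representation
\begin{equation}\label{DYrep}
\mathcal H_W=\EE\left\{\frac{\sup_z e^{W(z)}}{\int e^{W(z)}\,dz}\right\}.
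\end{equation}
\citet{DEH} traced \eqref{DYrep} back to the stationarity of the max-stable process and extended it to non-Gaussian $W$. Their argument multiplies the supremum by $\int e^W/\int e^W$ and re-roots the path at the integration variable of the numerator. A global quantity thereby becomes the expectation of a local ratio.

In this paper we apply that idea to the distance from a point of $M$ to the Brownian path. Each uncovered region is counted by integrating, over a slightly larger set, the reciprocal of the volume of that set. Distance functions are Lipschitz, so the ratio is bounded, and the problem of uniform integrability which arises in \citet{DEH} disappears. Our main result is that, for every $s\in\R$,
\begin{equation}\label{intromain}
\PP\left\{\frac{\kappa\ve^{d-2}}{V}\,\Cov\le d\ln\frac1\ve+d\ln\ln\frac1\ve+\ln\big(Vd^d(d-2)^d\,\Hd\big)+s\right\}\to e^{-e^{-s}}.
\end{equation}
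Here $\Hd$ is the constant \eqref{pick} of an explicit concave field, and we compute it in closed form. We also find the exact upper tail of $\Cov$, and the joint limit law of the number, positions and shapes of the last uncovered regions. All proofs cover stable motions as well.

The closest earlier results concern coverings by \emph{independent} small sets. In that setting \citet{Janson} proved a Gumbel law with a double logarithm, and \citet{Hall} showed that vacant regions look like cells of a hyperplane mosaic. Counting clumps by reciprocal volumes is the harmonic mean formula of \citet{Aldous}, and the change of measure behind \eqref{DYrep} goes back to \citet{SY}. Our estimates of hitting times adapt those of \citet{AB}.

Section \ref{sec2} introduces the constant $\Hd$ and states the limit theorems for the cover time. Section \ref{sec3} describes the last uncovered regions and ends with examples. The proofs are collected in Section \ref{proofs}, and the Appendix supplies the required facts on Green functions and hitting times.

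\section{The cover time and its Pickands constant}\label{sec2}

From now on $M$ is a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\ge1$. We write $\dist$ and $\vol$ for its distance and volume, and set $V=\vol(M)$ and $m=\vol/V$. We fix $\alpha\in(0,2]$ such that
$$\beta:=d-\alpha>0,$$
and let $X$ be the c\`adl\`ag Markov process on $M$ with generator $-(-\Delta/2)^{\alpha/2}$. There are two cases:
\begin{itemize}
\item[$\diamond$] $\alpha=2$, where $X$ is Brownian motion and $d\ge3$;
\item[$\diamond$] $\alpha<2$, where $X$ is Brownian motion evaluated along an independent subordinator $S$ with $\EE\{e^{-\lambda S_t}\}=\exp(-t\lambda^{\alpha/2})$.
\end{itemize}
Under $\PP_x$ the process starts at $x$, and under $\PP_m$ it is stationary. Define
$$D_t(y)=\inf_{r\le t}\dist(y,X_r),\qquad R_t=\max_{y\in M}D_t(y),\qquad \Cov=\inf\{t\ge0:R_t\le\ve\}.$$
The covering radius $R_t$ is non-increasing and right-continuous, so $\{\Cov\le t\}=\{R_t\le\ve\}$. The natural unit of time is $V/(\kappa\ve^\beta)$, where
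\begin{equation}\label{kappa}
\kappa=\frac{2^{\alpha/2}\pi^{d/2}\,\Gamma(d/2)}{\Gamma(\beta/2)\,\Gamma(\beta/2+1)}
\end{equation}
is the capacity of the unit ball for the corresponding process in $\R^d$. For $\alpha=2$ this is the constant in \eqref{first}. We address three questions:
\begin{itemize}
\item[a)] which Pickands constant governs the maxima of $D_t$;
\item[b)] how $\Cov$ fluctuates;
\item[c)] how likely it is that $\Cov$ is atypically large.
\end{itemize}

\subsection{The constant $\Hd$}\label{sec21}

Let $\sigma$ be the uniform probability measure on $\Sph$. Let $(r_i,\theta_i)_{i\ge1}$ be a Poisson process on $(0,\infty)\times\Sph$ with intensity $dr\,\sigma(d\theta)$. Put $r_0=0$, let $\theta_0$ be independent with law $\sigma$, and set
\begin{equation}\label{W}
W(z)=\min_{i\ge0}\big(r_i-\ip{z}{\theta_i}\big),\quad z\in\R^d .
\end{equation}
This field is concave and $1$-Lipschitz, and $W(0)=0$. It tends to $-\infty$ at least linearly, because the origin is almost surely interior to the convex hull of finitely many $\theta_i$. Its tail measure is the $\sigma$-finite measure on $C(\R^d)$ given by
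$$\mu(A)=\int_\R e^{-\xi}\,\PP\{\xi+W\in A\}\,d\xi .$$

\begin{lemma}\label{lemtail}
For $z_1,\dots,z_n\in\R^d$ and $s_1,\dots,s_n\in\R$,
\begin{equation}\label{orth}
\mu\{f: f(z_j)>s_j \text{ for all } j\}=\exp\Big(-\int\max_{j}\big(s_j+\ip{z_j}{\theta}\big)\,\sigma(d\theta)\Big).
\end{equation}
In particular, $\EE\{e^{W(z)}\}=1$, and $\mu$ is invariant under the shifts $f\mapsto f(\cdot+z)$.
\end{lemma}

Thus the max-stable field built from $W$ is stationary. The next lemma is the re-rooting argument of Lemmas 1 and 2 in \citet{DEH}, in the language of tail measures used by \citet{PS}.

\begin{lemma}\label{lemroot}
Let $F\ge0$ be a measurable, shift-invariant functional on $C(\R^d)$. The integral
\begin{equation}\label{root}
\int_{\{F>0\}} F(f)\,\frac{w(f(0))}{\int_{\R^d}w(f(z))\,dz}\,\mu(df)
\end{equation}
has the same value for all measurable $w:\R\to[0,\infty)$ for which the denominator lies in $(0,\infty)$ $\mu$-almost everywhere on $\{F>0\}$.
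\end{lemma}

Different weights $w$ give different expressions for the Pickands constant, and one of them can be evaluated. Let $\omega_d$ be the volume of the unit ball of $\R^d$, with $\omega_0=1$.

\begin{theorem}\label{thmH}
For the field \eqref{W} the limit \eqref{pick} exists, and it equals
$$\Hd=\EE\left\{\frac{\sup_z e^{W(z)}}{\int_{\R^d} e^{W(z)}\,dz}\right\}=\omega_d\left(\frac{\omega_{d-1}}{2d\,\omega_d}\right)^d .$$
\end{theorem}

For instance, $\mathcal H_1=1/2$, $\mathcal H_2=1/(4\pi)$ and $\mathcal H_3=\pi/384$.

\subsection{Gumbel fluctuations}

Define
$$a_\ve=d\ln\frac1\ve+d\ln\ln\frac1\ve+\ln\big(V(d\beta)^d\,\Hd\big),\qquad G_\ve=\frac{\kappa\ve^\beta}{V}\,\Cov-a_\ve .$$

\begin{theorem}\label{thmG}
For every starting point $x\in M$,
$$\lim_{\ve\downarrow0}\PP_x\{G_\ve\le s\}=\exp(-e^{-s}),\quad s\in\R,$$
and all moments of $G_\ve$ converge to those of the Gumbel law. In particular, with Euler's constant $\gamma_E$,
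$$\EE_x\{\Cov\}=\frac{V}{\kappa\ve^\beta}\big(a_\ve+\gamma_E+o(1)\big),\qquad \operatorname{Var}_x(\Cov)\sim\frac{\pi^2}{6}\Big(\frac{V}{\kappa\ve^\beta}\Big)^2 .$$
\end{theorem}

\begin{remark}
\begin{itemize}
\item[a)] The case $\alpha=2$ is \eqref{intromain}. The manifold enters only through its dimension and its volume.
\item[b)] The double logarithm reflects the diameter of the uncovered regions, which is of order $\ve/\ln(1/\ve)$. There is no such term on the discrete torus.
\item[c)] Setting formally $\alpha=0$ gives $\kappa=\omega_d$ and $\beta=d$. The sequence $a_\ve$ then becomes the centering of \citet{Janson} for coverings by independent balls.
\end{itemize}
\end{remark}

\subsection{The upper tail and the covering radius}

The following analogue of Pickands' theorem sharpens the upper large deviations of \citet{GdH} to an asymptotic equivalence.

\begin{theorem}\label{thmT}
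Suppose that $u=u(\ve)$ satisfies $u-a_\ve\to\infty$ and $u=O(\ln(1/\ve))$. Then for every $x\in M$,
$$\PP_x\Big\{\frac{\kappa\ve^\beta}{V}\,\Cov>u\Big\}\sim\Hd\,V\Big(\frac{\beta u}{\ve}\Big)^d e^{-u},\quad\ve\downarrow0 .$$
\end{theorem}

Theorem \ref{thmG} also determines the radius of the largest ball that the path has not entered.

\begin{corollary}\label{cor}
Let
$$b_t=\frac d\beta\ln\frac{\kappa t}{V}+\Big(d-\frac d\beta\Big)\ln\Big(\frac d\beta\ln t\Big)+\ln\big(V\beta^d\Hd\big).$$
Then $\PP_x\{\kappa tR_t^\beta/V-b_t\le s\}\to\exp(-e^{-s})$ as $t\to\infty$, for all $x\in M$ and $s\in\R$.
\end{corollary}

\section{A connection to Poisson hyperplane mosaics}\label{sec3}

The hyperplanes $\{z:\ip{z}{\theta_i}=r_i\}$, $i\ge1$, form a stationary isotropic Poisson process, with mean surface area $1/2$ per unit volume. They divide $\R^d$ into convex polytopes. Let $Z_0$ be the cell containing the origin and $Z$ the typical cell, and write $|\cdot|$ for Lebesgue measure. We use two classical facts \citep[Sections 10.3 and 10.4]{SW}. The mean number of cells per unit volume is $\gamma_d=\omega_d(\omega_{d-1}/(2d\omega_d))^d$, and
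\begin{equation}\label{typ}
\EE\{\Psi(Z_0)/|Z_0|\}=\gamma_d\,\EE\{\Psi(Z)\}
\end{equation}
for every measurable, translation-invariant $\Psi\ge0$. Theorem \ref{thmH} says that $\Hd=\gamma_d$. We now show that the cells themselves appear on the manifold. We work in the following range of times.

\begin{cond}\label{cond}
There are constants $0<c_1<c_2$ such that $u=u(\ve)$ satisfies $c_1\le u/\ln(1/\ve)\le c_2$ for all small $\ve$.
\end{cond}

Given $u$, we put
\begin{equation}\label{param}
t=\frac{Vu}{\kappa\ve^\beta},\qquad \ell=\frac{\ve}{\beta u},\qquad \Lambda=V\ell^{-d}e^{-u},\qquad U=\{y\in M:D_t(y)>\ve\}.
\end{equation}
So $U$ is the set that is uncovered at time $t$. Call two points of $U$ equivalent if they are joined by a finite chain in $U$ with steps of length at most $\ve$. The equivalence classes are the \emph{holes}. They are open, and there are finitely many of them.

Let $\mathbb K$ be the Gromov--Hausdorff space of compact metric spaces, and write $[K]$ for the class of $K$. For a nonempty open set $O\subset M$, let $y_O$ be the first term of a fixed dense sequence of $M$ that lies in $O$. The position, shape and volume of $O$ are recorded by
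$$\zeta(O)=\big(y_O,\ [(\overline O,\dist/\ell)],\ \ell^{-d}\vol(O)\big)\in M\times\mathbb K\times[0,\infty).$$
Finally, let $\Pi$ be the law of $(y,[Z],|Z|)$, where $y$ has law $m$ and is independent of $Z$.

\begin{theorem}\label{thmP}
Let $s\in\R$ and $u=a_\ve+s$. Under $\PP_x$, for every $x\in M$, the finite point process $\sum_{O}\delta_{\zeta(O)}$, where $O$ runs over the holes, converges in distribution to a Poisson process with intensity $e^{-s}\Pi$. The space of finite measures carries the weak topology.
\end{theorem}

\begin{remark}
In the limit there are $N$ holes, where $N$ is Poisson with mean $e^{-s}$. They are placed independently and uniformly on $M$, and their shapes are independent copies $Z^{(1)},\dots,Z^{(N)}$ of $Z$. In particular, $\ell^{-d}\vol(U)$ converges in distribution to $\sum_{i\le N}|Z^{(i)}|$. The limiting shapes depend neither on $M$ nor on $\alpha$.
\end{remark}

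In the following examples, $G$ is a standard Gumbel random variable.

\begin{example}
For Brownian motion on $\R^3/\mathbb Z^3$ we have $\kappa=2\pi$ and $\beta=1$. Hence
$$2\pi\ve\,\Cov-3\ln\frac1\ve-3\ln\ln\frac1\ve-\ln\frac{9\pi}{128}\ \xrightarrow{d}\ G .$$
The double logarithm cancels in Corollary \ref{cor}, which reads
$$2\pi tR_t-3\ln t-\ln(\pi^4/48)\ \xrightarrow{d}\ G .$$
\end{example}

\begin{example}
For Brownian motion on the unit sphere $\mathbb S^3$, one of the cases studied by \citet{Matthews}, we have $V=2\pi^2$. Therefore
$$\EE_x\{\Cov\}=\frac\pi\ve\Big(3\ln\frac1\ve+3\ln\ln\frac1\ve+\ln\frac{9\pi^3}{64}+\gamma_E+o(1)\Big).$$
\end{example}

\begin{example}
For the Cauchy process on $\R^2/\mathbb Z^2$, that is $\alpha=1$, we have $\kappa=2\sqrt2$ and
$$2\sqrt2\,\ve\,\Cov-2\ln\frac1\ve-2\ln\ln\frac1\ve+\ln\pi\ \xrightarrow{d}\ G .$$
\end{example}

\section{Proofs}\label{proofs}

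Positive constants $c,C$ may change from line to line. They do not depend on $\ve$ or on the choice of points in $M$. Open and closed balls are denoted by $B(x,r)$ and $\bar B(x,r)$, and $A^r$ is the closed $r$-neighbourhood of a set $A$. Each tangent space is identified isometrically with $\R^d$.

\proofof{Lemma \ref{lemtail}}
Put $\psi(\theta)=\max_j(s_j+\ip{z_j}{\theta})$. We have $\xi+W(z_j)>s_j$ for all $j$ if and only if $\xi+r_i>\psi(\theta_i)$ for all $i\ge0$. The probability of this event, multiplied by $e^{-\xi}$, is
$$\sigma\{\psi<\xi\}\,e^{-\xi-\int(\psi-\xi)_+d\sigma}=-\frac{d}{d\xi}\exp\Big(-\int\max(\psi,\xi)\,d\sigma\Big)$$
for almost every $\xi$. The function being differentiated is locally Lipschitz, so integration gives \eqref{orth}.

Since $\int\theta\,\sigma(d\theta)=0$, we get $\EE\{e^{W(z)}\}=\mu\{f(z)>0\}=1$, and the right side of \eqref{orth} is unchanged when all $z_j$ are translated by the same vector. The sets in \eqref{orth} have finite measure and form a $\pi$-system. This system generates the Borel $\sigma$-field and contains the exhausting sequence $\{f(0)>-n\}$. Hence $\mu$ is shift-invariant. \QED

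\proofof{Lemma \ref{lemroot}}
Let $w_1,w_2$ be two admissible weights, and put $S_i(f)=\int w_i(f(z))\,dz$. The functionals $F,S_1,S_2$ are shift-invariant. By Tonelli's theorem and Lemma \ref{lemtail}, with all $\mu$-integrals taken over $\{F>0\}$,
\begin{align*}
\int F\,\frac{w_1(f(0))}{S_1}\,d\mu&=\int_{\R^d}\int F\,\frac{w_1(f(0))\,w_2(f(z))}{S_1S_2}\,d\mu\,dz\\
&=\int_{\R^d}\int F\,\frac{w_1(f(-z))\,w_2(f(0))}{S_1S_2}\,d\mu\,dz=\int F\,\frac{w_2(f(0))}{S_2}\,d\mu .
\end{align*}
\QED

\proofof{Theorem \ref{thmH}}
The restriction of $\mu$ to $\{f(0)>0\}$ is the law of $\xi+W$ with $\xi$ standard exponential. In that case $(\xi+r_i,\theta_i)_{i\ge0}$ is a Poisson process on $(0,\infty)\times\Sph$ with intensity $dr\,\sigma(d\theta)$. So under this restriction $\{f\ge0\}$ has the law of $Z_0$.

Apply Lemma \ref{lemroot} with $F=\one\{\sup f>0\}$. For $w=\exp$, the integral \eqref{root} is
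$$\EE\left\{\frac{\int_\R e^{-\xi}\one\{\xi+\sup W>0\}\,d\xi}{\int e^{W(z)}dz}\right\}=\EE\left\{\frac{\sup_z e^{W(z)}}{\int e^{W(z)}dz}\right\}.$$
For $w=\one_{(0,\infty)}$ it is $\EE\{1/|Z_0|\}$, which equals $\gamma_d$ by \eqref{typ}.

Next let $K=[0,1]^d$. Inserting $\int\one\{f(z)>0\}\,dz/|\{f>0\}|$ and shifting by $z$, we obtain
$$\EE\Big\{\sup_{TK}e^W\Big\}=\mu\Big\{\sup_{TK}f>0\Big\}=\EE\left\{\frac{|TK-Z_0|}{|Z_0|}\right\}=T^d\,\EE\left\{\frac{|K-Z_0/T|}{|Z_0|}\right\},$$
where the differences of sets are Minkowski differences $\{a-b\}$. The left side is finite since $W$ is $1$-Lipschitz. As $T\to\infty$, the volume $|K-Z_0/T|$ decreases to $1$. Hence the limit \eqref{pick} exists and equals $\EE\{1/|Z_0|\}$. \QED

We shall need one more choice of weight. Comparing $w=\one_{(-1,\infty)}$ with $w=\one_{(0,\infty)}$ in Lemma \ref{lemroot}, and using \eqref{typ}, gives
\begin{equation}\label{key}
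\int_{\{f(0)>-1,\ \sup f>0\}}\frac{\Psi(\{f\ge0\})}{|\{f>-1\}|}\,\mu(df)=\Hd\,\EE\{\Psi(Z)\}
\end{equation}
for every measurable, translation-invariant $\Psi\ge0$.

The field $W$ will emerge from the first variation of capacity. For a probability measure $\nu$ on $\R^d$ let $I(\nu)=\iint|x-y|^{-\beta}\nu(dx)\nu(dy)$. We recall the following from \citet[Chapters I and II]{Landkof}. The energy $I$ is convex. On a compact set $E$ with nonempty interior it has a unique minimizer, the equilibrium measure. The minimum $I(E)$ equals $\Gamma(\alpha/2)\Gamma(\beta/2+1)/\Gamma(d/2)$ for the unit ball. We normalize capacity by
$$\capa(E)=I(\bar B(0,1))/I(E),$$
so that $\capa(\bar B(z,r))=r^\beta$. With the constant $c_{d,\alpha}$ of Lemma \ref{lemgreen} in the Appendix, \eqref{kappa} gives
\begin{equation}\label{norm}
c_{d,\alpha}\,I(E)=\frac1{\kappa\capa(E)} .
\end{equation}
Part (i) of the next lemma is a form of Hadamard's variational formula. We prove it because the perturbed sets are not smooth.

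\begin{lemma}\label{lemcap}
(i) Fix $z_1,\dots,z_n\in\R^d$ and $s_1,\dots,s_n\in\R$. As $h\downarrow0$,
$$\capa\Big(\bigcup_{j}\bar B\big(hz_j,1+hs_j+o(h)\big)\Big)=1+\beta h\int\max_j\big(s_j+\ip{z_j}{\theta}\big)\,\sigma(d\theta)+o(h).$$
(ii) For all $z\in\R^d$ we have $\capa(\bar B(0,1)\cup\bar B(z,1))\ge1+c\min(|z|,1)$.
\end{lemma}

\proofof{Lemma \ref{lemcap}}
(i) For a Lipschitz function $\psi$ on $\Sph$ let
$$E_h(\psi)=\{r\theta:\theta\in\Sph,\ 0\le r\le1+h\psi(\theta)\}.$$
Take $\psi(\theta)=\max_j(s_j+\ip{z_j}{\theta})$. For every $\vartheta>0$ and all small $h$, the union in the statement lies between $E_h(\psi-\vartheta)$ and $E_h(\psi+\vartheta)$. It therefore suffices to prove, for every Lipschitz $\psi$, that
\begin{equation}\label{had}
\capa(E_h(\psi))=1+\beta h\int\psi\,d\sigma+o(h).
\end{equation}

The vector field $v(x)=x\,\psi(x/|x|)$, with $v(0)=0$, is Lipschitz. For small $h$, the map $T_h=\mathrm{id}+hv$ is a homeomorphism from the closed unit ball onto $E_h(\psi)$. Uniformly in $x\ne y$,
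$$|T_hx-T_hy|^{-\beta}=|x-y|^{-\beta}\big(1-\beta h\,b(x,y)+O(h^2)\big),\quad b(x,y)=\frac{\ip{x-y}{v(x)-v(y)}}{|x-y|^2}.$$
The function $b$ is bounded, and continuous off the diagonal. For $\nu$ of finite energy put $J(\nu)=\iint b(x,y)|x-y|^{-\beta}\nu(dx)\nu(dy)$.

Let $\nu_h$ be the preimage under $T_h$ of the equilibrium measure of $E_h(\psi)$, so that $\nu_0$ is the equilibrium measure of the ball. The expansion above gives $I(\nu_h)\to I(\nu_0)$. Using $I(\nu_h)\ge I(\nu_0)$ for the lower bound and testing with $\nu_0$ for the upper bound, it also gives
\begin{equation}\label{sand}
I(\nu_0)-\beta hJ(\nu_h)-Ch^2\le I(E_h(\psi))\le I(\nu_0)-\beta hJ(\nu_0)+Ch^2 .
\end{equation}
By lower semicontinuity of $I$ and uniqueness of the minimizer, $\nu_h\to\nu_0$ weakly. For $K>\sup|b|$, the two kernels $(K\pm b(x,y))|x-y|^{-\beta}$, set equal to $+\infty$ on the diagonal, are positive and lower semicontinuous. Hence
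$$\liminf_{h\downarrow0}\big(KI(\nu_h)\pm J(\nu_h)\big)\ge KI(\nu_0)\pm J(\nu_0),$$
and so $J(\nu_h)\to J(\nu_0)$.

The number $J(\nu_0)$ is linear in $\psi$. It is unchanged when $\psi$ is composed with an orthogonal map, because $\nu_0$ is invariant under such maps. Averaging over the orthogonal group replaces $\psi$, and hence $b$, by the constant $\int\psi\,d\sigma$. Thus $J(\nu_0)=I(\nu_0)\int\psi\,d\sigma$, and \eqref{had} follows from \eqref{sand}.

(ii) Let $E(r)=\bar B(-re_1,1)\cup\bar B(re_1,1)$. For $r<r'$, translate the part of $E(r)$ in $\{x_1\ge0\}$ by $(r'-r)e_1$, and the rest by $-(r'-r)e_1$. This maps $E(r)$ into $E(r')$ without decreasing any distance. Hence $\capa(E(r))$ is non-decreasing in $r$. By (i) it has a positive right derivative at $r=0$, and the claim follows. \QED

We now turn to the manifold. Introduce an intermediate scale $\rho$ and an error $\eta$ by
$$\rho=\ve\exp\big(\sqrt{\ln(1/\ve)}\big),\qquad \eta=(\ve/\rho)^{\beta/2}.$$
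Every positive power of $\rho$ is $o(\eta^2)$, and $\eta$ tends to zero faster than every negative power of $\ln(1/\ve)$.

\begin{lemma}\label{lemhit}
Fix $k,n\ge1$. The following holds for all sufficiently small $\ve$. For $i\le k$ and $j\le n$ let $x_i\in M$, $|v_{ij}|\le4\rho$, $r_{ij}\in[\ve/2,2\ve]$ and $y_{ij}=\exp_{x_i}(v_{ij})$. Suppose that $\dist(y_{ij},y_{i'j'})\ge\rho$ whenever $i\ne i'$. Put
$$E_i^\pm=\bigcup_j\bar B\big(v_{ij},(1\pm\rho)r_{ij}\big)\subset\R^d,\qquad\lambda^\pm=\frac\kappa V\sum_i\capa(E_i^\pm).$$
Then for every $t\ge0$,
$$(1-\eta)\,e^{-(1+\eta)\lambda^+t}\le\PP_m\{D_t(y_{ij})>r_{ij}\text{ for all }i,j\}\le e^{-(1-\eta)\lambda^-t}.$$
\end{lemma}

\proofof{Lemma \ref{lemhit}}
On $B(0,5\rho)$ the map $\exp_{x_i}$ changes distances by a factor $1+O(\rho^2)$. Set
$$A^+=\bigcup_i\exp_{x_i}(E_i^+),\qquad A^-=\bigcup_{i,j}\bar B(y_{ij},r_{ij}).$$
Then $A^+$ contains every $\bar B(y_{ij},(1+\rho/2)r_{ij})$. Writing $\tau_A$ for the entrance time of $A$, the event in the lemma therefore contains $\{\tau_{A^+}>t\}$ and is contained in $\{\tau_{A^-}>t\}$. Note also that $c\ve^\beta\le\lambda^\pm\le C\ve^\beta$.

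The $k$ sets forming $A^+$ are at mutual distance at least $\rho/2$. Every probability measure on $A^+$ has the form $\nu=\sum_ip_i(\exp_{x_i})_*\nu_i$, with probability measures $\nu_i$ on $E_i^+$ and a probability vector $(p_i)$. By Lemma \ref{lemgreen}, its Green energy satisfies
\begin{equation}\label{energy}
I_M(\nu)=\big(1+O(\eta^2)\big)\,Vc_{d,\alpha}\sum_ip_i^2I(\nu_i)+O(\rho^{-\beta}).
\end{equation}
By \eqref{norm} and the Cauchy--Schwarz inequality, $Vc_{d,\alpha}\sum_ip_i^2I(\nu_i)\ge1/\lambda^+$. Since $\rho^{-\beta}=\eta^2\ve^{-\beta}$, Lemma \ref{lemAB}(i) gives
$$\EE_m\{\tau_{A^+}\}\ge(1-C\eta^2)/\lambda^+ .$$

For a bound in the other direction, take $p_i$ proportional to $\capa(E_i^-)$. Let $\nu_i$ be the equilibrium measure of $E_i^-$, convolved with a smooth probability density supported in $B(0,\rho\ve/4)$. By convexity, the convolution does not increase the energy. The resulting measure $\nu$ has a bounded density and is carried by $A^-$. So \eqref{energy} and Lemma \ref{lemAB}(i) give
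$$\EE_m\{\tau_{A^-}\}\le(1+C\eta^2)/\lambda^- .$$
Both inequalities of the lemma now follow from Lemma \ref{lemAB}(ii), because $\lambda^\pm=o(\eta^2)$. \QED

In the next three lemmas we assume Condition \ref{cond}, use the notation \eqref{param}, and put
$$Y(y)=\big(D_t(y)-\ve\big)/\ell,\qquad\text{so that } U=\{Y>0\}.$$
The field $Y$ is $\ell^{-1}$-Lipschitz. If $Y(y)>-b$, then $Y>-b-1$ on the ball $B(y,\ell)$, whose volume is at least $c\ell^d$. Hence for every $A\subset M$,
\begin{equation}\label{lip}
\one\{Y(y)>-b\text{ for some }y\in A\}\le C\ell^{-d}\int_{A^\ell}\one\{Y(y)>-b-1\}\vol(dy).
\end{equation}

\begin{lemma}\label{lemY}
Fix $k\ge1$ and $b\ge0$. For $x_1,\dots,x_k\in M$ let $\mathcal A_b=\{Y(x_i)>-b\text{ for all }i\}$. The bounds in (i)--(iii) are uniform in the points, in $L$, and in $u$ within the range of Condition \ref{cond}.

(i) If the $x_i$ are at mutual distance at least $\rho$, then $\PP_m\{\mathcal A_b\}\le Ce^{-ku}$ and $\PP_m\{\mathcal A_0\}=e^{-ku}(1+O(u\eta))$.

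(ii) If the $x_i$ are at mutual distance at least $5\rho$ and $\dist(x_1,y)\le4\rho$, then
$$\PP_m\{\mathcal A_b,\ Y(y)>-b\}\le Ce^{-ku}\exp\big(-c\min(\dist(x_1,y)/\ell,u)\big).$$

(iii) If the $x_i$ are at mutual distance at least $5\rho$ and $L\ge2$, then
$$\PP_m\{\mathcal A_b,\ Y(y)>-b\text{ for some $y$ with }L\ell\le\dist(x_1,y)\le3\rho\}\le Ce^{-ku}(e^{-cL}+\eta).$$

(iv) Let $x_1,\dots,x_k$ be fixed and distinct, and put $f_i^\ve(z)=Y(\exp_{x_i}(\ell z))$. Then $e^{ku}\PP_m\{\mathcal A_1\}\to e^k$. Given $\mathcal A_1$, the vector $(f_1^\ve,\dots,f_k^\ve)$ converges in distribution in $C(\bar B(0,L))^k$, for every $L$. The limit has independent components with law $\mu_1=e^{-1}\mu(\,\cdot\cap\{f(0)>-1\})$.
\end{lemma}

\proofof{Lemma \ref{lemY}}
We use Lemma \ref{lemhit}, noting that $\kappa t/V=u\ve^{-\beta}$ and $u\eta\to0$. Put $h=\ell/\ve=1/(\beta u)$; then $\rho=o(h)$.

In (i) we have $\lambda^\pm t=ku(1\pm\rho)^\beta(1-bh)^\beta$, which gives both claims. In (ii) the set $E_1^-$ consists of two balls of radius $(1-\rho)(1-bh)\ve$, whose centres are at distance $\dist(x_1,y)$. By scaling and Lemma \ref{lemcap}(ii),
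$$\lambda^-t\ge ku-C+c\min(\dist(x_1,y)/\ell,u).$$
For (iii), apply \eqref{lip} to the annulus, and then (ii) with $b+1$ in place of $b$. This bounds the probability by
$$Ce^{-ku}\Big(\int_{|z|\ge L-1}e^{-c|z|}\,dz+(\rho/\ell)^de^{-cu}\Big).$$
The last term in the bracket is $O(\eta)$ by Condition \ref{cond}.

For (iv), fix $z_{ij}\in\R^d$ and $s_{ij}\in\R$, and take $v_{ij}=\ell z_{ij}$ and $r_{ij}=\ve+\ell s_{ij}$. Then $E_i^\pm/\ve$ is the union over $j$ of the balls $\bar B(hz_{ij},1+hs_{ij}+o(h))$. Lemma \ref{lemcap}(i) yields
$$\lambda^\pm t=ku+\sum_i\int\max_j\big(s_{ij}+\ip{z_{ij}}{\theta}\big)\,\sigma(d\theta)+o(1).$$
Comparing with \eqref{orth}, we obtain
$$e^{ku}\,\PP_m\{f_i^\ve(z_{ij})>s_{ij}\text{ for all }i,j\}\to\prod_i\mu\{f(z_{ij})>s_{ij}\text{ for all }j\}.$$
Including the pair $(z_{i1},s_{i1})=(0,-1)$ for each $i$ gives the limit of $e^{ku}\PP_m\{\mathcal A_1\}$ and the convergence of the conditional finite-dimensional distributions. For small $\ve$ each $f_i^\ve$ is $2$-Lipschitz on $\bar B(0,L)$, so tightness follows from the Arzel\`a--Ascoli theorem. \QED

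We come to the counting argument. Divide the open set $U'=\{Y>-1\}$ into \emph{islands}, two points being in the same island if they are joined by a finite chain in $U'$ with steps of length at most $\rho$. An island is \emph{small} if its diameter is at most $\ve$. Let $\mathcal J$ be the family of small islands that meet $U$. If all islands are small, then the holes are exactly the sets $J\cap U$ with $J\in\mathcal J$.

\begin{lemma}\label{lemmom}
(i) The $\PP_m$-probability that some island is not small is $o(\Lambda)$.

(ii) Let $\varphi:M\times\mathbb K\times[0,\infty)\to[0,1]$ be continuous, and let $\Sigma_k$ be the sum of $\prod_{i\le k}\varphi(\zeta(J_i\cap U))$ over all ordered $k$-tuples of distinct $J_1,\dots,J_k\in\mathcal J$. Then
$$\lim_{\ve\downarrow0}\Lambda^{-k}\,\EE_m\{\Sigma_k\}=\Big(\Hd\int\varphi\,d\Pi\Big)^k .$$
\end{lemma}

\proofof{Lemma \ref{lemmom}}
(i) Suppose that an island contains two points at distance more than $\ve$. Follow a chain from the first point, $x$, until it leaves $\bar B(x,\ve)$. This produces $y\in U'$ with $\ve<\dist(x,y)\le2\rho$. Every $x'\in B(x,\ell)$ then satisfies $Y(x')>-2$ and $\ve/2\le\dist(x',y)\le3\rho$. Integrate over $x'$ as in \eqref{lip}, and apply Lemma \ref{lemY}(iii) with $k=1$, $b=2$ and $L=\beta u/2$. The probability is at most $C\Lambda(e^{-cu}+\eta)$.

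(ii) Define
$$\chi(x)=\frac{\varphi(\zeta(J\cap U))}{\vol(J)}\quad\text{if }x\in J\in\mathcal J,$$
and $\chi(x)=0$ if $x$ lies in no member of $\mathcal J$. Two points of small islands belong to different islands if and only if their distance exceeds $\rho$. We therefore have the exact identity
\begin{equation}\label{count}
\Sigma_k=\int_{\{\dist(x_i,x_j)>\rho,\ i\ne j\}}\ \prod_{i\le k}\chi(x_i)\,\vol(dx_1)\cdots\vol(dx_k).
\end{equation}
Each $J\in\mathcal J$ contains a ball of radius $\ell$ centred in $U$. Hence
\begin{equation}\label{bdd}
0\le\ell^d\chi(x)\le C\,\one\{Y(x)>-1\}.
\end{equation}
By Lemma \ref{lemY}(i), the function $e^{ku}\,\EE_m\{\prod_i\ell^d\chi(x_i)\}$ is bounded on the domain of integration in \eqref{count}, uniformly in $\ve$. By bounded convergence it remains to prove, for fixed distinct $x_1,\dots,x_k$, that
\begin{equation}\label{goal}
e^{ku}\,\EE_m\Big\{\prod_i\ell^d\chi(x_i)\Big\}\to\prod_i\Hd\,\EE\{\varphi(x_i,[Z],|Z|)\}.
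\end{equation}

The product on the left vanishes outside $\mathcal A_1$, so we condition on this event. Fix $L\ge2$. Let $\mathcal B_L$ be the event that, for each $i$, the set $U'$ has no point whose distance from $x_i$ lies in $[L\ell,3\rho]$. By Lemma \ref{lemY}(iii) and (iv),
\begin{equation}\label{BL}
\limsup_{\ve\downarrow0}\PP_m\{\mathcal B_L^c\mid\mathcal A_1\}\le Ce^{-cL}.
\end{equation}
On $\mathcal A_1\cap\mathcal B_L$ and for small $\ve$, the island of $x_i$ is $U'\cap B(x_i,L\ell)$, and it is small. On this event $\ell^d\chi(x_i)$ therefore coincides with
$$\Phi^\ve_{i,L}=\frac{\varphi\big(\zeta(U\cap B(x_i,L\ell))\big)}{\ell^{-d}\vol\big(U'\cap B(x_i,L\ell)\big)},$$
which we define to be $0$ if $U\cap B(x_i,L\ell)$ is empty. The variable $\Phi^\ve_{i,L}$ is a function of the restriction of $f_i^\ve$ to $B_L=B(0,L)$. By the Lipschitz property it is bounded by a constant that does not depend on $\ve$ or $L$.

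For $f\in C(\R^d)$ let $Z_L(f)$ be the closure of $\{f>0\}\cap B_L$, and put
$$\Phi_{i,L}(f)=\frac{\varphi\big(x_i,[Z_L(f)],|Z_L(f)|\big)}{|\{f>-1\}\cap B_L|},$$
again with value $0$ if $Z_L(f)$ is empty. For $\mu_1$-almost every $f$, the function $f$ is concave, $\sup_{B_L}f\ne0$, and the level sets $\{f=0\}$ and $\{f=-1\}$ are Lebesgue-null. The last two properties hold because, given $W$, they fail for at most countably many values of $\xi$.

Let $f$ have these properties, and suppose that $f_i^\ve\to f$ uniformly on $\bar B_L$. The volumes of $\{f_i^\ve>0\}\cap B_L$ and $\{f_i^\ve>-1\}\cap B_L$ converge to the corresponding volumes for $f$. If $\sup_{B_L}f<0$, then $Z_L(f_i^\ve)$ is eventually empty. If $\sup_{B_L}f>0$, concavity gives $Z_L(f)=\{f\ge0\}\cap\bar B_L$, and so $Z_L(f_i^\ve)\to Z_L(f)$ in the Hausdorff metric. Moreover, in the chart $z\mapsto\exp_{x_i}(\ell z)$ the distance $\dist/\ell$ and the density of $\ell^{-d}\vol$ converge uniformly on $\bar B_L$ to their Euclidean counterparts. It follows that $\Phi^\ve_{i,L}\to\Phi_{i,L}(f)$.

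Lemma \ref{lemY}(iv) and the extended continuous mapping theorem now give
$$e^{ku}\,\EE_m\Big\{\one_{\mathcal A_1}\prod_i\Phi^\ve_{i,L}\Big\}\to\prod_i\int_{\{f(0)>-1\}}\Phi_{i,L}(f)\,\mu(df).$$
By \eqref{bdd} and \eqref{BL}, the left side differs from the left side of \eqref{goal} by at most $Ce^{-cL}+o(1)$. Finally let $L\to\infty$. The set $\{f>-1\}$ is bounded for $\mu$-almost every $f$. By bounded convergence, the $i$th integral tends to the left side of \eqref{key} with $\Psi(K)=\varphi(x_i,[K],|K|)$. This proves \eqref{goal}. \QED

The last auxiliary result removes the assumption of a stationary start.

\begin{lemma}\label{lemstart}
Let $x\in M$ and $\vartheta>0$. Uniformly over events $\mathcal E$ determined by the set $U$,
$$|\PP_x\{\mathcal E\}-\PP_m\{\mathcal E\}|\le\vartheta\,\PP_m\{\mathcal E\}+o(\Lambda).$$
\end{lemma}

\proofof{Lemma \ref{lemstart}}
Let $q_r$ be the transition density of $X$ with respect to $m$, and fix $t_0$ with $\|q_{t_0}-1\|_\infty\le\vartheta$. Define $\tilde U$ like $U$, but from the path on $[t_0,t]$. The law of $\tilde U$ under $\PP_x$ has a density between $1-\vartheta$ and $1+\vartheta$ with respect to its law under $\PP_m$. It therefore suffices to show that $\{U\ne\tilde U\}$ has probability $o(\Lambda)$ under both measures.

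Let $\mathcal R$ be the closure of $X([0,t_0])$. By Lemma \ref{lemhit} with $k=n=1$ and $\ve\downarrow0$, a given point is almost surely not hit under $\PP_m$. Since $X_r$ has a density for every $r>0$, the same holds at positive times under $\PP_x$. The closure adds only countably many points to the range, so $m(\mathcal R)=0$ almost surely, by Fubini's theorem.

If $U\ne\tilde U$, then $\tilde U$ meets $\mathcal R^\ve$. By the Markov property at time $1$ and Lemma \ref{lemhit}, for all $y,z\in M$,
$$\PP_z\{D_{t-t_0}(y)>\ve-\ell\}\le\|q_1\|_\infty\,\PP_m\{D_{t-t_0-1}(y)>\ve-\ell\}\le Ce^{-u}.$$
Now condition on the path up to time $t_0$ and apply \eqref{lip} to the remaining path. The conditional probability of $\{U\ne\tilde U\}$ is at most $C\Lambda\,m(\mathcal R^{2\ve})$. The expectation of $m(\mathcal R^{2\ve})$ tends to $0$ by bounded convergence. \QED

In the remaining proofs we use the identity
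\begin{equation}\label{HL}
\Hd\Lambda=\Big(\frac{u}{d\ln(1/\ve)}\Big)^d e^{a_\ve-u},
\end{equation}
which is immediate from \eqref{param} and the definition of $a_\ve$.

\proofof{Theorem \ref{thmP}}
By \eqref{HL}, $\Hd\Lambda\to e^{-s}$. By Lemma \ref{lemstart} we may work under $\PP_m$, and by Lemma \ref{lemmom}(i) we may replace the holes by the sets $J\cap U$, $J\in\mathcal J$. Let $\varphi$ be as in Lemma \ref{lemmom}(ii), and put $\Sigma_0=1$. By the Bonferroni inequalities, the partial sums of $\sum_{k\ge0}(-1)^k\Sigma_k/k!$ are alternately upper and lower bounds for $\prod_{J\in\mathcal J}(1-\varphi(\zeta(J\cap U)))$. Take expectations, let $\ve\downarrow0$, and then let the number of terms tend to infinity. This gives
\begin{equation}\label{pgf}
\EE_m\Big\{\prod_{J\in\mathcal J}\big(1-\varphi(\zeta(J\cap U))\big)\Big\}\to\exp\Big(-e^{-s}\int\varphi\,d\Pi\Big).
\end{equation}
For $\varphi=1-e^{-g}$, with $g\ge0$ bounded and continuous, this is convergence of the Laplace functionals to that of the Poisson process. It implies convergence in distribution \citep[Chapter 4]{Kallenberg}. \QED

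\proofof{Theorem \ref{thmT}}
Condition \ref{cond} holds, and $\Lambda\to0$ by \eqref{HL}. Let $N=\#\mathcal J$. Lemma \ref{lemmom}(ii) with $\varphi\equiv1$ gives $\EE_m\{N\}\sim\Hd\Lambda$ and $\EE_m\{N(N-1)\}=O(\Lambda^2)$. Hence $\PP_m\{N\ge1\}\sim\Hd\Lambda$. By Lemma \ref{lemmom}(i), also $\PP_m\{U\ne\emptyset\}\sim\Hd\Lambda$. As $\vartheta$ in Lemma \ref{lemstart} is arbitrary, the same holds under $\PP_x$. Since $\{U\ne\emptyset\}=\{\Cov>t\}$, this is the claim. \QED

\proofof{Theorem \ref{thmG}}
For $u=a_\ve+s$ we have $\{G_\ve\le s\}=\{U=\emptyset\}$. So the limit law follows from Theorem \ref{thmP}. For the moments it is enough to show that, for all small $\ve$,
\begin{equation}\label{tails}
\PP_x\{G_\ve>s\}\le Ce^{-s/2},\qquad\PP_x\{G_\ve\le-s\}\le Ce^{-c\sqrt s},\qquad s\ge0 .
\end{equation}

For the upper tail let $t=V(a_\ve+s)/(\kappa\ve^\beta)$ and $\ell_0=\ve/(\beta a_\ve)$. If $R_t>\ve$, then $D_t>\ve-\ell_0$ on some ball of radius $\ell_0$. We use the Markov property at time $1$ and Lemma \ref{lemhit}, which holds for all times, to get
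\begin{align*}
\PP_x\{G_\ve>s\}&\le C\ell_0^{-d}\sup_y\PP_m\{D_{t-1}(y)>\ve-\ell_0\}\\
&\le C\ell_0^{-d}\exp\big(-(1-C/a_\ve)(a_\ve+s)\big)\le Ce^{-s/2}.
\end{align*}
The last step uses that $\ell_0^{-d}e^{-a_\ve}$ is bounded.

For the lower tail, first let $0\le s\le s_\ve:=\sqrt{\ln(1/\ve)}$ and $u=a_\ve-s$. Then $\Lambda\ge ce^s$ by \eqref{HL}. Fix a ball $B_0$ and $r_0>0$ with $\dist(x,B_0)\ge3r_0$, and put $\Xi=\vol(U\cap B_0)$. Lemma \ref{lemY}(i) gives $\EE_m\{\Xi\}=\vol(B_0)e^{-u}(1+O(u\eta))$. In the second moment we use Lemma \ref{lemY}(i) for pairs at distance at least $\rho$, and Lemma \ref{lemY}(ii) for the other pairs. This yields
$$\EE_m\{\Xi^2\}\le(1+Cu\eta)\big(\EE_m\{\Xi\}\big)^2+C\ell^de^{-u}.$$
By Chebyshev's inequality,
$$\PP_m\{U\cap B_0=\emptyset\}\le C(u\eta+\Lambda^{-1})\le Ce^{-cs}.$$

Let $t_0\in(0,1]$. Smooth functions belong to the domain of the generator of $X$ on $C(M)$. Apply Dynkin's formula to a smooth nonnegative function that vanishes at $x$ and equals $1$ outside $B(x,r_0)$. It shows that $X$ leaves $B(x,r_0)$ by time $t_0$ with probability at most $Ct_0$. If $X$ does not leave this ball and $\Cov\le t$, then $B_0$ is covered by the path on $[t_0,t_0+t]$. Since $\|q_{t_0}\|_\infty\le Ct_0^{-d/\alpha}$,
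$$\PP_x\{G_\ve\le-s\}\le Ct_0+Ct_0^{-d/\alpha}e^{-cs}.$$
Choosing $t_0=e^{-c's}$ with $c'>0$ small gives a bound $Ce^{-c''s}$ for $0\le s\le s_\ve$. For $s_\ve<s\le a_\ve$, monotonicity gives the bound $Ce^{-c''s_\ve}\le Ce^{-c\sqrt s}$. For $s>a_\ve$ the probability is zero. This proves \eqref{tails}. \QED

\proofof{Corollary \ref{cor}}
For large $t$, define $u=b_t+s$ and $\ve=(Vu/(\kappa t))^{1/\beta}$. Then $u\sim(d/\beta)\ln t\sim d\ln(1/\ve)$, and
$$\Hd\Lambda=\Hd V\beta^d\,u^{d-d/\beta}(\kappa t/V)^{d/\beta}e^{-u}\to e^{-s}.$$
So $u-a_\ve\to s$ by \eqref{HL}. The event in the corollary is $\{R_t\le\ve\}=\{G_\ve\le u-a_\ve\}$. Theorem \ref{thmG} and the continuity of the Gumbel law complete the proof. \QED

\section{Appendix}

Let $p_r(x,y)$ be the heat kernel of $\Delta/2$ with respect to $\vol$. As $r\to\infty$, $Vp_r\to1$ uniformly and exponentially fast. The Minakshisundaram--Pleijel expansion \citep[Chapter 3]{Rosenberg} gives, uniformly in $x,y\in M$ and $r\in(0,1]$,
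\begin{equation}\label{heat}
p_r(x,y)=(2\pi r)^{-d/2}e^{-\dist(x,y)^2/(2r)}\big(1+O(\dist(x,y)^2+r)\big)+O(1).
\end{equation}
The transition density of $X$ with respect to $m$ is $q_t=\EE\{Vp_{S_t}\}$, where $S_t=t$ if $\alpha=2$. Since $S_t$ has the law of $t^{2/\alpha}S_1$, and $S_1$ has all negative moments, we have $\|q_t\|_\infty\le C(1+t^{-d/\alpha})$ and $\|q_t-1\|_\infty\to0$ as $t\to\infty$. The semigroup $P_t$ of $X$ is symmetric on $L^2(m)$ and has a spectral gap $\lambda_1>0$.

Define the Green function and the Green energy by
\begin{equation}\label{green}
\mathsf G(x,y)=\frac1{\Gamma(\alpha/2)}\int_0^\infty r^{\alpha/2-1}\big(Vp_r(x,y)-1\big)\,dr,\qquad I_M(\nu)=\iint \mathsf G\,d\nu\,d\nu .
\end{equation}
The potential measure of $S$ has density $r^{\alpha/2-1}/\Gamma(\alpha/2)$. Hence for bounded measurable $g$ with mean $\bar g=\int g\,dm$,
\begin{equation}\label{pot}
\mathsf Gg(x):=\int \mathsf G(x,y)g(y)\,m(dy)=\int_0^\infty\big(P_tg(x)-\bar g\big)\,dt .
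\end{equation}
Each kernel $Vp_r-1$ is positive semidefinite. So the Cauchy--Schwarz inequality holds for mutual Green energies of probability measures with finite energy.

\begin{lemma}\label{lemgreen}
Let $c_{d,\alpha}=\Gamma(\beta/2)/(2^{\alpha/2}\pi^{d/2}\Gamma(\alpha/2))$ and $\beta_0=\min(1,\beta)$. For $x\ne y$,
$$\big|\mathsf G(x,y)-Vc_{d,\alpha}\dist(x,y)^{-\beta}\big|\le C\dist(x,y)^{\beta_0-\beta}.$$
Moreover, $\mathsf G$ is continuous off the diagonal, bounded below and lower semicontinuous.
\end{lemma}

\proofof{Lemma \ref{lemgreen}}
Write $\varrho=\dist(x,y)$ and insert \eqref{heat} into \eqref{green}. The range $r\ge1$ and the bounded terms contribute $O(1)$. The Gaussian term contributes $Vc_{d,\alpha}\varrho^{-\beta}+O(1)$. The remaining error is at most
$$C\varrho^{2-\beta}+C\int_0^1r^{-\beta/2}e^{-\varrho^2/(2r)}\,dr .$$
The integral is bounded if $\beta\le1$. If $\beta>1$, it is $O(\varrho^{1-\beta})$, because $e^{-\varrho^2/(2r)}\le C(r/\varrho^2)^{(\beta-1)/2}$. Continuity off the diagonal follows by dominated convergence. The other two properties follow since $\mathsf G=+\infty$ on the diagonal and $\mathsf G\to+\infty$ as $\varrho\to0$. \QED

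For finite reversible chains, part (i) of the following lemma is the extremal characterization of mean hitting times \citep[Chapter 3]{AF}, and part (ii) is due to \citet{AB}. We give proofs in our setting.

\begin{lemma}\label{lemAB}
Let $A\ne M$ be a compact set with nonempty interior. Put $\tau=\tau_A=\inf\{t\ge0:X_t\in A\}$ and $T_A=\EE_m\{\tau\}$.

(i) Some probability measure $\nu_A$ on $A$ satisfies $I_M(\nu_A)\le T_A$. Every probability measure $\nu$ on $A$ with a bounded density satisfies $I_M(\nu)\ge T_A$.

(ii) For all $t\ge0$,
$$\Big(1-\frac1{\lambda_1T_A}\Big)e^{-t/T_A}\le\PP_m\{\tau>t\}\le\exp\Big(-\frac{t}{T_A+1/\lambda_1}\Big).$$
\end{lemma}

\proofof{Lemma \ref{lemAB}}
Since $m(A)>0$ and $q_t\to1$ uniformly, $\sup_x\PP_x\{\tau>t\}$ decays exponentially. The killed semigroup $Q_tg(x)=\EE_x\{g(X_t);\tau>t\}$ is symmetric and strongly continuous on $L^2(M\setminus A,m)$ \citep[Chapter 4]{FOT}.

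(i) Let $\nu_A$ be the law of $X_\tau$ under $\PP_m$. It is carried by $A$, by right-continuity of the paths. For bounded measurable $g$, the function $\mathsf Gg$ is continuous. By \eqref{pot}, the process $\mathsf Gg(X_t)+\int_0^t(g(X_r)-\bar g)\,dr$ is a right-continuous martingale. Optional stopping under $\PP_m$ and the symmetry of $Q_t$ give
$$0=\int \mathsf Gg\,dm=\int g(y)\big(\mathsf G\nu_A(y)+\EE_y\{\tau\}-T_A\big)\,m(dy),$$
where $\mathsf G\nu_A(y)=\int\mathsf G(y,z)\,\nu_A(dz)$. Thus $\mathsf G\nu_A(y)=T_A-\EE_y\{\tau\}$ for almost every $y$. By lower semicontinuity, $\mathsf G\nu_A\le T_A$ everywhere, and so $I_M(\nu_A)\le T_A$.

Furthermore, $\mathsf G\nu_A=T_A$ almost everywhere on $A$. If $\nu$ is carried by $A$ and has a bounded density, then
$$T_A^2=\Big(\int \mathsf G\nu_A\,d\nu\Big)^2\le I_M(\nu)\,I_M(\nu_A)\le I_M(\nu)\,T_A .$$

(ii) The kernel of $Q_t$ is dominated by $q_t$, so $Q_t$ is compact. Its norm is therefore $e^{-\lambda t}$ for some $\lambda\in(0,\infty)$, and there is a nonnegative unit eigenfunction $\phi$ with $Q_t\phi=e^{-\lambda t}\phi$. Extend $\phi$ by zero to $A$, and let $\bar\phi=\int\phi\,dm$. Then
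$$e^{-\lambda t}=\ip{\phi}{Q_t\phi}\le\ip{\phi}{P_t\phi}\le\bar\phi^2+(1-\bar\phi^2)e^{-\lambda_1t}.$$
Comparing derivatives at $t=0$ gives $1-\bar\phi^2\le\lambda/\lambda_1$. Since $\PP_m\{\tau>t\}=\ip{1}{Q_t1}$, the spectral theorem yields
$$(1-\lambda/\lambda_1)e^{-\lambda t}\le\bar\phi^2e^{-\lambda t}\le\PP_m\{\tau>t\}\le e^{-\lambda t}.$$
Integrating over $t$ gives $1/\lambda-1/\lambda_1\le T_A\le1/\lambda$. Substituting these bounds for $\lambda$ in the last display proves (ii). \QED

\end{document}
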